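\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\def\OS{\mathcal{O}_S}
\def\OK{\mathcal{O}_K}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\SL{\mathbf{SL}}
\def\GL{\mathbf{GL}}
\def\G{\Gamma}
\def\La{\Lambda}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\Hom{{\rm Hom}}
\def\Aut{{\rm Aut}}
\def\Cl{{\rm Cl}}
\def\Nm{{\rm N}}

\title[Laurent polynomial points of $\SL_2$ over global fields]
{On finite generation of $S$-integer Laurent polynomial points of $\SL_2$ over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Our main result is

\begin{thm}\label{t;main}
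Let $\OS$ be a ring of $S$-integers in a global field $K$. If $\OS$ has infinitely many units, then $\SL_2(\OS[t,t^{-1}])$ is finitely generated.
\end{thm}

In particular, $\SL_2(\OK[t,t^{-1}])$ is finitely generated for every number field $K$ other than $\mathbb{Q}$ and the imaginary quadratic fields, and $\SL_2(\mathbb{F}_q[s,s^{-1},t,t^{-1}])$ is finitely generated for every $q$.

None of these groups is finitely presented \cite{KM}. If $K$ is a function field, the hypothesis on units is necessary, since without it the quotient $\SL_2(\OS)$ is not finitely generated \cite{OM}.

Elementary matrices do not generate $\SL_2(\OS[t,t^{-1}])$ when the class number of $\OS$ exceeds $1$ \cite{Ch}. Our proof shows that they do generate once $S$ is large.

\begin{thm}\label{t;elem}
Every global field $K$ has a finite set of places $S_0$ such that $\SL_2(\OS[t,t^{-1}])$ is generated by elementary matrices for all finite $S\supseteq S_0$.
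\end{thm}

\begin{cor}\label{c;rap}
If $K$ is a global field and $B$ is a finitely generated subring of $K(t)$, then $\SL_2(B)$ is contained in a finitely generated subgroup of $\SL_2(K(t))$.
\end{cor}

\subsection{Related results}
Mohammadi--Wortman showed that $\mathbf{G}(\OK[t])$ is not finitely generated if the absolutely almost simple group $\mathbf{G}$ has $K$-rank $1$, and not of type $FP_2$ if it has $K$-rank $2$ \cite{MW}. Gandini proved their conjecture for all ranks \cite{Ga}.

These results belong to a program of Bux--Wortman on linear groups over rings of functions on curves \cite{BW}. The first case in which the known obstructions leave room for finite generation is $\SL_2$ with two places at infinity, which is the case treated here. Bux--Wortman proved that $\SL_2(\OK[t,t^{-1}])$ is not of type $FP_2$, and they noted that finite generation was open for $K=\mathbb{Q}$. The question for $\mathbb{F}_q[s,s^{-1},t,t^{-1}]$ is recorded as open in \cite[\S 3]{Ab1}.

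Suslin proved that $\SL_n(\OK[t,t^{-1}])$ is generated by elementary matrices for $n\geq 3$ \cite{Su}. Bachmuth--Mochizuki proved the same for $\SL_2(D[t,t^{-1}])$ when $D$ is a discrete valuation ring \cite{BM}. Extending a result of Ionin--Semidetnov \cite{IS}, Abramenko showed that elementary generation fails for $\SL_2(F[s,s^{-1},t,t^{-1}])$ if the field $F$ is not algebraic over a finite field \cite{Ab2}. In the same paper he announces joint work with Bux showing that $\SL_2(\mathbb{Z}[t,t^{-1}])$ is generated by elementary matrices. That case lies outside Theorem~\ref{t;main}, and we do not use it.

Corollary~\ref{c;rap} answers a question of Rapinchuk \cite[Question 1.1]{Ab1} for $\SL_2$ over $K(t)$. Abramenko showed that the answer is negative over $K(s,t)$ \cite{Ab1}.

Filtering a product of trees by the instability of vector bundles goes back to Serre and Stuhler \cite{Se,St}; see also \cite{BKW}. We measure instability modulo all primes of $\OS$ at once, and this leaves one explicit family of vertices to be removed. We remove them with Dirichlet's theorem, in the manner of Bass--Milnor--Serre \cite{BMS}, and an induction on primes modeled on Tate's method for $K_2$ \cite{BT}.

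\section{Preliminaries and notation}\label{sec;notation}

From here on, $S$ is a finite set of places of $K$ that contains the archimedean ones, and $|S|\geq 2$. The last condition says that $\OS^\times$ is infinite. We write
$$A=\OS,\qquad R=A[t,t^{-1}],\qquad \G=\GL_2(R).$$
A \emph{prime} is a nonzero prime ideal of $A$, and $\Nm\fa=|A/\fa|$.

A \emph{line} in a projective $A$-module $M$ of rank $2$ is a direct summand of rank $1$. Lines correspond to $1$-dimensional subspaces of $M\otimes K$. If $M=\xi\oplus\eta$ is a sum of lines, then every line $y\neq\xi$ corresponds to the graph of a unique $\phi\in\Hom(\eta,\xi)\otimes K$, and
\begin{equation}\label{e;den}
M/(\xi+y)\cong A/\fb,\quad\text{where}\quad \fb=\{\,a\in A\mid a\phi\in\Hom(\eta,\xi)\,\}.
\end{equation}
We call $\fb$ the \emph{denominator} of $\phi$.

\subsection{Vertices as vector bundles}
Let $T_0$ and $T_\infty$ be the Bruhat--Tits trees of $\GL_2(K(t))$ at $t=0$ and $t=\infty$. Let $X$ be the $1$-skeleton of $T_0\times T_\infty$, on which $\G$ acts diagonally.

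A vertex $z$ of $X$ is represented by lattices $L_0,L_\infty\subseteq K(t)^2$ over the two local rings. Put $P_i=R^2\cap L_i$. For large $k$ we have $t^kA[t]^2\subseteq P_0\subseteq t^{-k}A[t]^2$. The quotient $t^{-k}A[t]^2/P_0$ is finitely generated and torsion-free over $A$. It is therefore projective over $A$, and has projective dimension at most $1$ over $A[t]$. Hence $P_0$ is projective over $A[t]$, and likewise $P_\infty$ is projective over $A[t^{-1}]$.

Gluing $P_0$ and $P_\infty$ along $R^2$ gives a vector bundle $\cE=\cE_z$ of rank $2$ on $\mathbb{P}^1_A$, well defined up to twisting by $\cO(k)$. Vertices with isomorphic bundles lie in the same $\G$-orbit. The stabilizer of $z$ in $\G$ is generated by $\Aut(\cE)$ and the scalar $t$.

The fibers of $\cE$ at $0$ and $\infty$ are
$$\La_0=P_0/tP_0\qquad\text{and}\qquad\La_\infty=P_\infty/t^{-1}P_\infty.$$
The determinant of $P_0$ is an invertible $A[t]$-submodule of $R$ that becomes $R$ when $t$ is inverted, so it is generated by a power of $t$. Thus $\La_0$ has trivial determinant and is a free $A$-module. The same holds for $\La_\infty$.

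The neighbors of $z$ in the direction of $T_i$ correspond to the lines $\ell\subseteq\La_i$. The neighbor $z(\ell)$ has as its bundle the kernel of $\cE\to\La_i/\ell$, which we call the \emph{modification} of $\cE$ at $\ell$. Since $\La_i/\ell$ is flat over $A$, modification commutes with reduction modulo primes. If $\ell\subseteq\La_0$ and $\ell'\subseteq\La_\infty$, then $z$, $z(\ell)$ and $z(\ell')$ are three vertices of a square. The fourth, $z(\ell,\ell')$, is obtained by making both modifications.

\subsection{Two arithmetic theorems}
For a nonzero ideal $\fm$, let $\Cl(\fm)$ be the ray class group of $A$ modulo $\fm$. We regard it as the group of isomorphism classes of pairs $(\fc,\mu)$, where $\fc$ is an invertible $A$-module and $\mu:\fc\to A/\fm$ is a surjection. An ideal $\fb$ prime to $\fm$, with its reduction map, has a class $[\fb]$. The group is finite, and there is an exact sequence
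$$(A/\fm)^\times\to\Cl(\fm)\to\Cl(A)\to 1.$$

Dirichlet's theorem says that each class contains infinitely many primes; see the appendix to Chapter I of \cite{BMS}. We use it in the following form.

\begin{thm}[Dirichlet]\label{t;dir}
Suppose $\fc$ is an invertible $A$-module and $a\in\fc$ generates $\fc/\fm\fc$. Then there are infinitely many primes $\fq$ such that $\fq\fc=A\alpha$ for some $\alpha\equiv a \pmod{\fm\fc}$.
\end{thm}

Let $G(\fm)$ be the group of matrices $\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)\in\SL_2(A)$ with $a-1,d-1,b\in\fm$. Let $E(\fm)$ be the subgroup generated by the matrices $\left(\begin{smallmatrix}1&b\\ 0&1\end{smallmatrix}\right)$ with $b\in\fm$ and $\left(\begin{smallmatrix}1&0\\ c&1\end{smallmatrix}\right)$ with $c\in A$. Because $A^\times$ is infinite, the theorem of Vaserstein and Liehl \cite{Va,Li} gives $G(\fm)/E(\fm)\cong SK_1(A,\fm)$. The computation of that group in \cite{BMS} yields

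\begin{thm}[Vaserstein--Liehl]\label{t;vas}
We have $G(\fm)=E(\fm)$ if $S$ contains a place that is not complex, or if $\fm$ is prime to the number of roots of unity in $K$.
\end{thm}

In particular, $\SL_2(A)$ is generated by elementary matrices.

\section{A connected subgraph of $X$}\label{sec;height}

Over a field, a bundle of rank $2$ on the projective line is isomorphic to $\cO(a)\oplus\cO(b)$ with $a\geq b$. We call $a-b$ its \emph{gap}. If the gap is positive, then the subbundle $\cO(a)$ is unique, and we call its fibers at $0$ and $\infty$ the \emph{unstable lines}.

\begin{lem}\label{l;field}
Over a field, a modification changes the gap by $\pm1$. If the gap is positive, a modification lowers it exactly when it is made at a line that is not unstable. If the gap is at least $2$, two such modifications, one at $0$ and one at $\infty$, lower it by $2$.
\end{lem}

\begin{proof}
If $a=b$, every modification has gap $1$. Suppose $a>b$. The modification at an unstable line is $\cO(a)\oplus\cO(b-1)$. A section of $\cO(a-b)$ can take arbitrary values at $0$ and $\infty$, so the complement $\cO(b)$ can be chosen to pass through any given lines at $0$ and $\infty$ that are not unstable. One modification then gives $\cO(a-1)\oplus\cO(b)$, and both give $\cO(a-2)\oplus\cO(b)$.
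\end{proof}

For a vertex $z$, let $g_K(z)$ be the gap of $\cE_z$ over $K$, and let $g_\fp(z)$ be the gap of its reduction modulo $\fp$. These numbers all have the same parity, and $g_\fp(z)\geq g_K(z)$ by semicontinuity. A splitting over $K$ extends to all but finitely many primes. At those primes $g_\fp(z)=g_K(z)$, and the unstable lines, if there are any, are the reductions of the unstable lines over $K$.

We define the \emph{height} of $z$ to be
$$h(z)=\max_\fp g_\fp(z).$$
Adjacent vertices have heights of opposite parity. We call a line in $\La_i$ \emph{generic} if its reduction is not unstable at any prime with $g_\fp(z)>0$.

\begin{lem}\label{l;generic}
For every vertex, both $\La_0$ and $\La_\infty$ contain generic lines.
\end{lem}

\begin{proof}
If $g_K(z)=0$, only finitely many primes impose a condition, and weak approximation applies. Otherwise, write $\La_i=\xi\oplus\eta$, where $\xi$ is the unstable line over $K$. Outside a finite set of primes, the graph of $\phi\in\Hom(\eta,\xi)\otimes K$ satisfies the condition at $\fp$ whenever $\phi$ is integral at $\fp$. At each remaining prime, the condition holds for a nonempty $\fp$-adically open set of $\phi$. Strong approximation for the additive group provides a suitable $\phi$.
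\end{proof}

Let $Y$ be the full subgraph of $X$ on the vertices of height at most $2$.

\begin{prop}\label{p;connected}
The graph $Y$ is connected.
\end{prop}

\begin{proof}
Take a path in $X$ between two vertices of $Y$. Suppose that its greatest height is $n\geq 3$, attained at $z$. By parity, the two neighbors of $z$ on the path have height less than $n$. It suffices to join them through vertices of height less than $n$.

Choose generic lines $\ell_0\subseteq\La_0$ and $\ell_\infty\subseteq\La_\infty$. By Lemma~\ref{l;field}, both $z(\ell_0)$ and $z(\ell_\infty)$ have height less than $n$.

Let $\ell\subseteq\La_0$ be any line with $h(z(\ell))<n$. We claim that $z'=z(\ell,\ell_\infty)$ also has height less than $n$. If $g_\fp(z)=n$, then neither $\ell$ nor $\ell_\infty$ is unstable at $\fp$, so $g_\fp(z')=n-2$. If $0<g_\fp(z)<n$, then modifying at $\ell_\infty$ lowers the gap, so $g_\fp(z')\leq g_\fp(z)$. If $g_\fp(z)=0$, then $g_\fp(z')\leq 2$. This proves the claim.

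Thus $z(\ell)$ is joined to $z(\ell_\infty)$ below height $n$. This applies in particular to $\ell=\ell_0$. By symmetry, every neighbor of height less than $n$ in the direction of $T_\infty$ is joined to $z(\ell_0)$ below height $n$.
\end{proof}

\section{The vertices of $Y$}\label{sec;vertices}

We call a vertex of $Y$ \emph{odd} if its height is $1$, and \emph{balanced} if $g_K=0$. The remaining vertices of $Y$ have $g_K=2$. Every edge of $Y$ has exactly one odd endpoint, and every neighbor of an odd vertex lies in $Y$. By Lemma~\ref{l;generic}, every vertex of $Y$ that is not odd has an odd neighbor.

If a vertex of $Y$ is not balanced, then its gap has the same value $g\in\{1,2\}$ at all primes. After a twist,
\begin{equation}\label{e;split}
\cE\cong(\fa\otimes\cO(g))\oplus(\fa'\otimes\cO)
\end{equation}
for invertible $A$-modules $\fa$ and $\fa'$. Indeed, by cohomology and base change, $\fa=H^0(\cE(-g))$ is invertible and $\fa\otimes\cO(g)$ is a subbundle. The resulting extension splits because $H^1(\cO(g))=0$.

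Now let $v$ be balanced, and twist $\cE=\cE_v$ to have degree $0$. Each reduction of $\cE$ is $\cO\oplus\cO$ or $\cO(1)\oplus\cO(-1)$. Hence $H^1(\cE(-1))$ is a finitely generated torsion module whose fibers have dimension at most $1$, and so
$$H^1(\cE(-1))\cong A/J$$
for a nonzero ideal $J$. We call $J$ the \emph{level} of $v$. The primes dividing $J$ are those with $g_\fp(v)=2$.

\begin{lem}\label{l;level}
Let $w$ be an odd vertex, let $\xi\subseteq\La_i$ be its unstable line, and let $y\neq\xi$ be another line in $\La_i$. Then $w(y)$ is balanced, and its level $\fb$ is given by $\La_i/(\xi+y)\cong A/\fb$.
\end{lem}

\begin{proof}
The vertex is balanced by Lemma~\ref{l;field}, applied over $K$. Write $\cE_w$ as in \eqref{e;split}, and let $\cE'$ be its modification at $y$, which has degree $0$. We have $H^1(\cE_w(-1))=0$, and $H^0(\cE_w(-1))$ maps isomorphically onto $\xi$. The long exact sequence identifies $H^1(\cE'(-1))$ with the cokernel of $\xi\to\La_i/y$.
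\end{proof}

Return to a balanced vertex $v$ of level $J$. Since $H^1(\cE)=0$, the module $H=H^0(\cE)$ is projective of rank $2$, and its formation commutes with reduction. Since $H^0(\cE(-1))=0$, evaluation at $i=0,\infty$ gives exact sequences
\begin{equation}\label{e;eval}
0\to H\to\La_i\to A/J\to 0.
\end{equation}
We use them to regard $\La_0$ and $\La_\infty$ as lattices in $H\otimes K$.

Localize at a prime $\fp$ dividing $J$, and let $j$ generate $J$ there. By \eqref{e;eval}, there are primitive vectors $e,f\in H$ such that $\La_0$ is generated by $H$ and $e/j$, and $\La_\infty$ is generated by $H$ and $f/j$. Modulo $\fp$, the elements of $H$ are the sections of the summand $\cO(1)$. The section $e$ vanishes at $0$ and the section $f$ vanishes at $\infty$, so they are independent modulo $\fp$. Therefore, locally at $\fp$,
\begin{equation}\label{e;local}
H=\langle e,f\rangle,\qquad \La_0=\langle e/j,f\rangle,\qquad\La_\infty=\langle e,f/j\rangle.
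\end{equation}
The unstable lines are the images of $H$. They are spanned by $f$ in $\La_0/\fp\La_0$ and by $e$ in $\La_\infty/\fp\La_\infty$. At primes that do not divide $J$, the three lattices agree.

Suppose $J\neq A$, and put $M=\La_\infty$. By \eqref{e;local}, there is a surjection
$$\lambda:M\to A/J^2$$
with kernel $J\La_0$. We call a line $x\subseteq M$ \emph{null} if $\lambda(x)=0$, and we call a line $y\subseteq M$ \emph{full} if $\lambda(y)=A/J^2$.

Let $L(v)$ be the complete bipartite graph on the null lines and the full lines. We label the edge $(x,y)$ with the ideal $\fb$ for which $M/(x+y)\cong A/\fb$. Equivalently, the image of $y$ in $M/x$ is $\fb(M/x)$. Since $\lambda$ factors through $M/x$ and $y$ is full, $\fb$ is prime to $J$.

\begin{lem}\label{l;link}
The odd neighbors of $v$ correspond bijectively to the vertices of $L(v)$. If an edge of $L(v)$ has label $\fb$, then the two corresponding odd vertices are both adjacent to a balanced vertex of level $\fb$.
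\end{lem}

\begin{proof}
The odd neighbors of $v$ correspond to the generic lines in $\La_0$ and $\La_\infty$. We use \eqref{e;local} at each prime dividing $J$. A line in $\La_\infty$ is generic exactly when it has local generators of the form $f/j+ce$, that is, when it is full. A line $\ell\subseteq\La_0$ is generic exactly when it has local generators of the form $e/j+cf$. This happens exactly when $J\ell$ is a line in $M$, and the lines obtained in this way are the null lines.

Let $x=J\ell$ be null, let $y$ be full, and put $w=v(\ell)$. The fiber of $\cE_w$ at $\infty$ is still $M$. Its unstable line is the image of $H^0(\cE_w)=H\cap\ell$, so it equals $x$. By Lemma~\ref{l;level}, the vertex $w(y)=v(\ell,y)$ is balanced of level $\fb$. It is adjacent to $v(\ell)$ and to $v(y)$.
\end{proof}

\section{Stabilizers and cocompact subgraphs}\label{sec;stab}

For $N\geq 1$, let $Y_N$ be obtained from $Y$ by deleting the balanced vertices whose level has norm greater than $N$. This is a $\G$-invariant subgraph.

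\begin{lem}\label{l;cocompact}
The group $\G$ has finitely many orbits of vertices and edges in $Y_N$.
\end{lem}

\begin{proof}
By \eqref{e;split} and the finiteness of $\Cl(A)$, there are finitely many orbits of odd vertices. Fix an odd vertex $w$, and write $\La_i=\xi\oplus\eta$ as in \eqref{e;split}. Its neighbors in the direction of $T_i$, other than $w(\xi)$, correspond to the elements $\phi\in\Hom(\eta,\xi)\otimes K$. By \eqref{e;den} and Lemma~\ref{l;level}, the level of such a neighbor is the denominator of $\phi$.

The unipotent automorphisms of $\cE_w$ translate $\phi$ by arbitrary elements of $\Hom(\eta,\xi)$. Modulo these translations, only finitely many $\phi$ have a denominator of norm at most $N$. So there are finitely many orbits of edges. Every vertex of $Y_N$ is odd or has an odd neighbor, so there are finitely many orbits of vertices.
\end{proof}

\begin{lem}\label{l;stab}
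The stabilizer in $\G$ of any vertex of $Y$ is finitely generated.
\end{lem}

\begin{proof}
We must show that $\Aut(\cE)$ is finitely generated. For a bundle as in \eqref{e;split}, this group is
$$(A^\times\times A^\times)\ltimes\Hom(\fa',\fa)^{g+1}.$$
The group $A^\times$ is finitely generated, so it suffices to know that $A$ is a finitely generated module over $\mathbb{Z}[A^\times]$. If $K$ is a number field, then $A=\OK[u^{-1}]$ for some unit $u$ of $A$. If $K$ is a function field with constant field $\mathbb{F}_q$, then since $|S|\geq2$ there is a unit $u$ with nonzero valuation at every place in $S$, and $A$ is finite over $\mathbb{F}_q[u,u^{-1}]$. Either way the claim follows.

For a balanced vertex of level $J$, consider the evaluation map $H\otimes\cO\to\cE$. Its determinant is a map between line bundles of degree $0$, so it is constant along $\mathbb{P}^1$, and by \eqref{e;eval} it defines the ideal $J$. Hence
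$$J\cE\subseteq H\otimes\cO\subseteq\cE.$$
It follows that $\Aut(\cE)$ embeds in $\GL(H)$, and that its image contains the principal congruence subgroup of level $J$. So $\Aut(\cE)$ is commensurable with $\GL_2(A)$, which is finitely generated because $|S|\geq 2$ \cite{OM}.
\end{proof}

\section{Small generators for ray class groups}\label{sec;ray}

\begin{lem}\label{l;ray}
For all but finitely many primes $\fp$, the group $\Cl(\fp^2)$ is generated by the classes of the primes $\fq$ with $\Nm\fq<\Nm\fp$.
\end{lem}

\begin{proof}
Call a prime \emph{small} if its norm is less than $\Nm\fp$. We may assume that the small primes generate $\Cl(A)$.

Suppose first that $K$ is a number field of degree $d$, and write $n=\Nm\fp$. Let $U\leq(A/\fp^2)^\times$ consist of the residues of those $x\in K^\times$ for which the fractional ideal $xA$ involves only small primes. It suffices to show that $U=(A/\fp^2)^\times$. The constants below depend only on $K$.

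We first show that $U$ surjects onto $(A/\fp)^\times$. Fix an integral basis of $\OK$. More than $\sqrt n$ elements of $\OK$ have all their coordinates in $[0,n^{1/2d}]$. Given $z\in(A/\fp)^\times$, the pigeonhole principle provides differences $a,b$ of such elements, not both zero, with $a\equiv zb\pmod\fp$. Their norms are at most $C\sqrt n$ in absolute value, which is less than $n$ for large $n$. So neither can be a nonzero element of $\fp$. It follows that both are nonzero and involve only small primes, and $z$ is the residue of $a/b$.

Next let ${\rm ht}(x)=\prod_v\max(1,|x|_v)$ be the height on $K$, with the normalized absolute values. A nonzero element of height less than $n$ involves only small primes. If $x\neq x'$ are congruent modulo $\fp^2$, then
$$n^2\leq {\rm ht}(x-x')\leq 2^d\,{\rm ht}(x)\,{\rm ht}(x').$$
Hence the nonzero elements of height at most $n/2^d$ give distinct elements of $U$. By Schanuel's theorem \cite{Sc}, the number of elements of $K$ of height at most $T$ is asymptotic to a positive multiple of $T^2$. So the index of $U$ is bounded independently of $\fp$.

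For large $n$, this index is less than the characteristic $p$ of $A/\fp$. Then $U$ contains the kernel of $(A/\fp^2)^\times\to(A/\fp)^\times$, which is a $p$-group. This finishes the proof for number fields.

Now suppose that $K$ is the function field of a smooth projective curve $\mathcal{C}$ of genus $\gamma$, with constant field $\mathbb{F}_q$. Let $\chi$ be a nontrivial character of $\Cl(\fp^2)$ that is trivial on the small primes. We regard $\chi$ as an idele class character that is trivial at the places in $S$. It does not factor through $\Cl(A)$, so it is ramified, with conductor dividing $\fp^2$. By Weil's theorem \cite[Chapter 9]{Ro}, its $L$-function is a polynomial of degree at most $2\gamma-2+2\deg\fp$ whose inverse roots have absolute value $\sqrt q$.

Put $k=\deg\fp-1$. The character $\chi$ is trivial on every place $v$ of degree at most $k$, so
$$|\mathcal{C}(\mathbb{F}_{q^k})|=\sum_{\deg v\,\mid\, k}\deg v\cdot\chi(v)^{k/\deg v}\leq(2\gamma+2k)q^{k/2}.$$
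The left side is at least $q^k-2\gamma q^{k/2}$. This bounds $k$, and hence leaves only finitely many $\fp$.
\end{proof}

\section{Connected subgraphs of $L(v)$}\label{sec;links}

In this section $v$ is a balanced vertex of level $J\neq A$. Two complementary lines, one null and one full, span an edge of $L(v)$ with label $A$.

Any complement of a null line is full. Conversely, every full line $y$ has a null complement. To see this, write $M=y\oplus y'$. Since $y'$ is projective, there is a map $\psi:y'\to y$ with $\lambda\psi=\lambda$ on $y'$, and the graph of $-\psi$ is null.

\begin{lem}\label{l;primes}
The edges whose label is $A$ or a prime form a connected spanning subgraph of $L(v)$.
\end{lem}

\begin{proof}
By the remarks above, it suffices to join two distinct null lines $x_1$ and $x_2$. Let $f_i$ be the projection of $M$ onto $\fc_i=M/x_i$, and let $M/(x_1+x_2)\cong A/\fd$. Then $\fd\subseteq J^2$, because $\lambda$ vanishes on both lines. The map
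$$(f_1,f_2):M\to\fc_1\oplus\fc_2$$
is injective, with cokernel isomorphic to $A/\fd$. So its image contains $\fd\fc_1\oplus\fd\fc_2$.

Choose $m\in M$ such that $f_1(m)$ generates $\fc_1/\fd\fc_1$. The lines $x_1$ and $x_2$ agree modulo every prime dividing $\fd$, so $f_2(m)$ generates $\fc_2/\fd\fc_2$. By Theorem~\ref{t;dir}, there are distinct primes $\fq_1,\fq_2$ and elements $\alpha_i\equiv f_i(m)\pmod{\fd\fc_i}$ with $A\alpha_i=\fq_i\fc_i$.

The pair $(\alpha_1,\alpha_2)$ is the image of some $m'\in M$. Since $\fq_1\neq\fq_2$, the module $y=Am'$ is a line. It is full, because $\lambda$ factors through $\fc_1/\fd\fc_1$ and $\alpha_1$ generates that module. The edges $(x_1,y)$ and $(x_2,y)$ have labels $\fq_1$ and $\fq_2$.
\end{proof}

Lemma~\ref{l;primes} gives no control on the size of the labels. When the level is prime, we can do better.

\begin{lem}\label{l;smaller}
Suppose that $J=\fp$ is prime, that $G(\fp^2)=E(\fp^2)$, and that $\Cl(\fp^2)$ is generated by primes of norm less than $\Nm\fp$. Then the edges whose label is $A$, or a prime of norm less than $\Nm\fp$, form a connected spanning subgraph of $L(v)$.
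\end{lem}

\begin{proof}
Let $L'$ be the spanning subgraph in question. To a full line $y$ we assign the class $[y]=(y,\lambda)$ in $\Cl(\fp^2)$, and to a null line $x$ we assign the class $[x]=(M/x,\lambda)$. If the edge $(x,y)$ has label $\fb$, then $y$ maps isomorphically onto $\fb(M/x)$, compatibly with $\lambda$. Thus
$$[y]=[\fb][x].$$

Let $y$ be full, with null complement $x_0$, and let $\fq$ be a prime of norm less than $\Nm\fp$. Choose
$$\phi\in\fq^{-1}\fp^2\Hom(x_0,y)\quad\text{with}\quad\phi\notin\Hom(x_0,y).$$
The graph of $\phi$ defines a null line $x$, and by \eqref{e;den} the edge $(x,y)$ has label $\fq$. Any complement of $x$ is a full line of class $[y][\fq]^{-1}$, and it is joined to $y$ in $L'$.

These primes $\fq$ generate the finite group $\Cl(\fp^2)$. So every vertex of $L'$ is joined to a full line of trivial class, that is, to a line $Am$ with $\lambda(m)=1$. It remains to join any two lines of this kind.

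Fix one of them, $Am_1$. Since $M$ is free, a null complement of $Am_1$ is free, say with generator $m_2$. In the basis $m_1,m_2$, the map $\lambda$ is the first coordinate modulo $\fp^2$. The group $G(\fp^2)$ preserves $\lambda$, so it acts on $L'$.

Let $Am$ be any line with $\lambda(m)=1$. A null complement of $Am$ has a generator $m'$ such that the matrix with columns $m$ and $m'$ has determinant $1$. This matrix lies in $G(\fp^2)=E(\fp^2)$, and it sends $m_1$ to $m$.

Each of the defining generators of $E(\fp^2)$ fixes $m_1$ or $m_2$, and $(Am_2,Am_1)$ is an edge of $L'$. Therefore $E(\fp^2)$ preserves the component of $L'$ that contains this edge, and that component contains $Am$.
\end{proof}

\section{Proof of Theorem~\ref{t;main}}\label{sec;proof}

By Theorem~\ref{t;vas} and Lemma~\ref{l;ray}, we can choose $N\geq1$ so that the hypotheses of Lemma~\ref{l;smaller} hold for every prime of norm greater than $N$.

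\begin{prop}\label{p;YN}
For any such $N$, the graph $Y_N$ is connected.
\end{prop}

\begin{proof}
Say that a balanced vertex is \emph{resolved} if all of its odd neighbors lie in one component of $Y_N$. Balanced vertices that belong to $Y_N$ are resolved, and these include all vertices of level $A$.

By Lemma~\ref{l;link}, a balanced vertex $v$ of level other than $A$ is resolved provided that $L(v)$ has a connected spanning subgraph with the following property: for each label $\fb$ in the subgraph, all balanced vertices of level $\fb$ are resolved.

Lemma~\ref{l;smaller} and induction on the norm now show that every vertex of prime level is resolved. Lemma~\ref{l;primes} then shows that every balanced vertex is resolved.

Two vertices of $Y_N$ are joined by a path in $Y$, by Proposition~\ref{p;connected}. Any vertex of this path that lies outside $Y_N$ is balanced, and its two neighbors on the path are odd. Since it is resolved, we can bypass it inside $Y_N$.
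\end{proof}

A group is finitely generated if it acts on a connected graph with finitely many orbits of vertices and edges and with finitely generated vertex stabilizers \cite{Br}. So Lemmas~\ref{l;cocompact} and~\ref{l;stab} and Proposition~\ref{p;YN} show that $\G$ is finitely generated.

Let $Z\leq\G$ be the group of scalar matrices. The group $R^\times=A^\times\times\langle t\rangle$ is finitely generated, so its squares have finite index, and $Z\cdot\SL_2(R)$ has finite index in $\G$. Hence
$$\SL_2(R)/\{\pm1\}\cong Z\cdot\SL_2(R)/Z$$
is finitely generated, and so is $\SL_2(R)$. \qed

\section{Proofs of Theorem~\ref{t;elem} and Corollary~\ref{c;rap}}\label{sec;elem}

\begin{proof}[Proof of Theorem~\ref{t;elem}]
Fix a set of places $S_1$ as in Section~\ref{sec;notation}. Let $S_0\supseteq S_1$ be a finite set that contains a nonarchimedean place, primes generating $\Cl(\cO_{S_1})$, and the exceptions to Lemma~\ref{l;ray} for $\cO_{S_1}$.

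Suppose $S\supseteq S_0$. Then $A=\OS$ is a principal ideal domain. For each prime $\fp$ of $A$, the group $\Cl(\fp^2)$ is a quotient of the corresponding group for $\cO_{S_1}$, and the primes in $S$ become trivial in this quotient. Together with Theorem~\ref{t;vas}, this shows that the hypotheses of Lemma~\ref{l;smaller} hold for every prime. Thus $Y_1$ is connected by Proposition~\ref{p;YN}.

Let $\G'\leq\G$ be generated by the elementary and the diagonal matrices. Call a vertex \emph{standard} if it lies in the product of the two apartments for the diagonal torus. Up to conjugation by a diagonal matrix, the stabilizer of a standard vertex is either a group of triangular matrices or $\langle t\rangle\cdot\GL_2(A)$. So it lies in $\G'$.

Let $z$ be a standard vertex of $Y_1$. We claim that its stabilizer moves any neighbor of $z$ in $Y_1$ to a standard vertex. If $z$ has gap $0$, this holds because $\GL_2(A)$ is transitive on lines. If $z$ has positive gap, then the neighbor is given by the unstable line $\xi$ or by a complement of $\xi$. The first is standard, and the unipotent automorphisms of $\cE_z$ are transitive on the complements of $\xi$.

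Since $Y_1$ is connected, it follows that each of its vertices is a $\G'$-translate of a standard vertex. The standard vertices of gap $0$ form a single orbit under the diagonal matrices. If $v_0$ is one of them, then $\G v_0=\G'v_0$, and so $\G=\G'$.

Diagonal matrices normalize the group generated by the elementary matrices, and those of determinant $1$ belong to it. Hence that group is $\SL_2(R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c;rap}]
There are distinct monic irreducible polynomials $\pi_1,\ldots,\pi_k\in K[t]$, all different from $t$, such that for $S$ sufficiently large they lie in $\OS[t]$ and $B\subseteq R_k$, where
$$R_i=\OS[t,(t\pi_1\cdots\pi_i)^{-1}].$$
Enlarge $S$ so that the polynomials $t,\pi_1,\ldots,\pi_k$ are pairwise comaximal in $\OS[t]$, and so that each ring $\OS[t]/(\pi_i)$ is integrally closed with trivial class group.

Then $R_{i-1}/(\pi_i)=\OS[t]/(\pi_i)$ is a principal ring of $S'$-integers in a finite extension of $K$, with $|S'|\geq 2$. By Theorem~\ref{t;vas}, its group $\SL_2$ is generated by elementary matrices. So the map $\SL_2(R_{i-1})\to\SL_2(R_{i-1}/(\pi_i))$ is onto.

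We now apply \cite[Theorem 3.6]{Ab2}. It says that if $\pi$ is a prime element of a noetherian domain $D$, if $D/(\pi)$ is a principal ideal domain, and if $\SL_2(D)\to\SL_2(D/(\pi))$ is onto, then $\SL_2(D[1/\pi])$ is generated by $\SL_2(D)$ and its conjugate by ${\rm diag}(\pi^{-1},1)$. The group $\SL_2(R_0)$ is finitely generated by Theorem~\ref{t;main}. By induction, so is $\SL_2(R_k)$, which contains $\SL_2(B)$.
\end{proof}

\section{Other rings and ranks}

Apart from $\mathbb{Z}$, for which see the announcement in \cite{Ab2}, the only rings of $S$-integers for which we have not decided the finite generation of $\SL_2(\OS[t,t^{-1}])$ are the rings of integers of imaginary quadratic fields. Everything in Sections~\ref{sec;height}--\ref{sec;ray} remains true for them, as does Lemma~\ref{l;primes}. The one missing ingredient is the equality $G(\fp^2)=E(\fp^2)$ in Lemma~\ref{l;smaller}.

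\begin{question}
For which imaginary quadratic fields $K$ is $\SL_2(\OK[t,t^{-1}])$ finitely generated?
\end{question}

In higher rank, the product of trees becomes a product of two Euclidean buildings. The theorem of Bux--K\"ohl--Witzel \cite{BKW} for $\SL_n(\mathbb{F}_q[t,t^{-1}])$ suggests the following question, which Theorem~\ref{t;main} answers for $n=2$. We do not answer it for larger $n$.

\begin{question}
If $\OS$ has infinitely many units, is $\SL_n(\OS[t,t^{-1}])$ of type $F_{2n-3}$?
\end{question}

\end{document}
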